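\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\frm{\mathfrak{m}}
\def\frq{\mathfrak{q}}
\def\oO{\overline{\mathcal{O}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title[Ordinary varieties and hypersurface sections]{Ordinary varieties and the Hasse--Witt matrices of their hypersurface sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

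\thanks{\emph{Mathematics Subject Classification}. Primary 14G17; Secondary 14F30, 13A35.}

\begin{abstract}
We study the following question: if $X$ is an ordinary smooth projective variety in characteristic $p>0$, does a general hypersurface section of $X$ of large degree have invertible Hasse--Witt matrix? We prove that it does, in every dimension and every characteristic. It follows that general complete intersection curves and surfaces in $X$ of rapidly increasing degrees are ordinary, and that every ordinary abelian variety is a quotient of an ordinary Jacobian.
\end{abstract}

\maketitle

\section{Introduction}

For about fifty years, a guiding expectation in positive characteristic has been that Frobenius acts on the cohomology of a sufficiently general variety in the least degenerate possible way. The basic invariant is the Hasse--Witt matrix of an $m$-dimensional projective variety $Y$, that is, the action of Frobenius on $H^m(Y,\cO_Y)$. A condition stronger than its invertibility was introduced in \cite{BK}: a smooth $Y$ is \emph{ordinary} if $H^j(Y,B^i_Y)=0$ for all $i$ and $j$, where $B^i_Y=d\Omega_Y^{i-1}$ is the sheaf of locally exact forms.

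The expectation is well understood in projective space. A general hypersurface has invertible Hasse--Witt matrix (see \cite{Miller} and \cite{Koblitz}, and \cite{AS} for a short proof), and a general complete intersection is ordinary \cite{Illusie}. Invertibility is also known for general hypersurfaces in smooth toric varieties \cite{HLYY}. The proofs rely on degenerations to unions of linear spaces, or on monomial bases.

Much less is known for a general section $Y$ of degree $d\gg0$ of an arbitrary $n$-dimensional variety $X$. This problem goes back to Katz \cite{Katz}, who used the Hasse--Witt matrix to study the vanishing cohomology of $Y$, and to Koblitz \cite{Koblitz}, who proved invertibility in an asymptotic sense: the matrix has size of order $d^n$, while its nilpotent part has size $O(d^{n-1})$. Some hypothesis is needed for actual invertibility, since part of the cohomology of $Y$ comes from $X$. The natural form of the problem is the following. To our knowledge, it was open even for surfaces.

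\begin{question}\label{question}
Let $X$ be an ordinary smooth projective variety. Is the Hasse--Witt matrix of a general hypersurface section of $X$ of large degree invertible?
\end{question}

We give a positive answer. In fact, we only need the following consequence of ordinarity:
\begin{equation}\tag{$*$}
\text{Frobenius is bijective on } H^i(X,\cO_X)\text{, and } H^0(X,B_X^i)=0,\ \text{ for all } i<\dim X.
\end{equation}

\begin{theorem}\label{thm_main}
Let $X$ be a smooth, connected projective variety of dimension $n\geq1$ over an algebraically closed field of characteristic $p>0$, and let $A$ be an ample line bundle on $X$. The following are equivalent:
\begin{enumerate}
\item[i)] $X$ satisfies $(*)$.
\item[ii)] For all $d\gg0$ and general $Y\in|A^d|$, Frobenius is bijective on $H^i(Y,\cO_Y)$, and $H^0(Y,B^i_Y)=0$, for every $i$.
\end{enumerate}
\end{theorem}

We emphasize that $p$ is fixed and arbitrary, and that $X$ is not assumed to lift to characteristic zero. For curves and surfaces, the conclusion is equivalent to ordinarity. This gives the following two consequences.

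\begin{corollary}\label{cor_ci}
If $X$ is ordinary, then a general complete intersection in $X$ of degrees $0\ll d_1\ll\cdots\ll d_m$ has invertible Hasse--Witt matrix, and it is ordinary if its dimension is at most two. In particular, if $\dim X\leq3$, then a general hypersurface section of large degree is ordinary.
\end{corollary}

\begin{corollary}\label{cor_curves}
Let $X$ be smooth, connected and projective, of dimension $n\geq2$. A general complete intersection curve in $X$ of degrees $0\ll d_1\ll\cdots\ll d_{n-1}$ is ordinary if and only if Frobenius is bijective on $H^1(X,\cO_X)$. Every ordinary abelian variety is a quotient of the Jacobian of an ordinary curve.
\end{corollary}

Our argument shares one step with the method of Musta\c{t}\u{a} and Srinivas \cite{MS}. They turn a problem about singularities into one about the Cartier operator on forms with poles along a reduced simple normal crossings divisor. After adding a general ample divisor, they decide this problem on the strata, where the bijectivity of Frobenius is supplied by a conjecture. We use the same reduction to strata, with induction on dimension in place of the conjecture. When a hypersurface degenerates to a union of two, the intersection is under control, but the two components are not. The new point is that their failures of invertibility cancel against each other when the union is smoothed. To see this we make the components highly tangent at finitely many points, each of which contributes a dominant term of rank one. If these terms did not suffice, $X$ would carry a nonzero locally exact $(n-1)$-form.

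One can ask the stronger question whether $Y$ is ordinary whenever $X$ is. We do not prove this when $\dim Y\geq3$, since our argument does not control the sheaves $B^i_Y$ with $1<i<\dim Y$ in higher cohomological degrees. We also obtain no effective bound for $d$.

In \S\ref{sec_review} we set the notation and collect what we need about the Cartier operator. Section~\ref{sec_points} treats hypersurfaces with prescribed singular points, assuming the theorem for the ambient variety. In \S\ref{sec_pairs} we apply these results in dimension $n-1$ to pairs of tangent hypersurfaces, and show that the corank of the general Hasse--Witt matrix is eventually constant. We prove in \S\ref{sec_proof} that this constant is zero.

\section{A review of the trace map}\label{sec_review}

In this section we describe the operators that we study, and two ways of deforming them. We work over an algebraically closed field $k$ of characteristic $p>0$. Our results are unaffected by enlarging $k$, so we assume that $k$ is uncountable. Varieties are smooth, projective and connected, except that every finite reduced scheme counts as a variety of dimension zero. Each variety carries an ample line bundle $A$, which we restrict to its subvarieties.

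\subsection{The operator attached to a hypersurface}
Let $X$ have dimension $n$. The Cartier operator gives the \emph{trace map} $\Tr\colon F_*\omega_X\to\omega_X$ (see \cite[\S3.3]{MS}). It has kernel $B^n_X$, extends to rational forms, commutes with residues, and is Serre dual to Frobenius. If $x_1,\ldots,x_n$ are coordinates at $y$, then
\begin{equation}\label{eq_local}
\Tr(u\,dx)(y)=\lambda^{1/p}dx,\quad\text{where $\lambda$ is the coefficient of $(x_1\cdots x_n)^{p-1}$ in $u$.}
\end{equation}
We put $b(X)=h^0(X,B^n_X)$. Thus $b(X)=0$ if and only if the Hasse--Witt matrix of $X$ is invertible. This always holds if $n=0$.

Let $R_d=H^0(X,A^d)$ and $H_d=H^0(X,\omega_X\otimes A^d)$. We write $R_d(Z)$ and $H_d(Z)$ for the corresponding spaces on a subvariety $Z$. If $S$ is a finite set, then $H_d(-S)$ consists of the sections vanishing on $S$. For $f\in R_d$ we define
$$T_f\colon H_d\to H_d,\qquad T_f(s)=\Tr(f^{p-1}s).$$
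Under $s\mapsto s/f$, this is the trace on forms with poles along ${\rm div}(f)$. If $h\in R_e$, then $T_{hf}(hs)=hT_f(s)$. If $h$ defines a smooth divisor $Z$, then
$$T_{hf}(s)|_Z=T_{f|_Z}(s|_Z)\quad\text{for } s\in H_{d+e},$$
where $s|_Z\in H_d(Z)$ is the residue of $s/h$.

For $f\neq0$, let $K_f$ and $Q_f$ be the kernel and the cokernel of $T_f$ on $H_d/fH_0$. We put
$$a(d)=\min_{0\neq f\in R_d}\dim K_f.$$

These maps are $p^{-1}$-linear, and their matrices are regular functions of the $p$-th roots of the parameters. Ranks are therefore semicontinuous as usual, and the above minimum is attained for general $f$. After taking $p$-th powers, the equations of a kernel become linear, with coefficients regular in the parameters. Hence kernels of constant dimension form algebraic vector bundles.

For $g\in R_d$ we have a well-defined map
$$M_g\colon K_f\to Q_f,\qquad M_g(u)=[\Tr(f^{p-2}gu)].$$

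\begin{lemma}\label{lem_first}
We have $a(d)\leq\dim K_f-\rank M_g$.
\end{lemma}

\begin{proof}
Let $f_t=f+t^pg$. Modulo $t^2$, the subspace $f_tH_0$ is constant, and $T_{f_t}(s)=T_f(s)-t\Tr(f^{p-2}gs)$. After eliminating a maximal invertible block of the matrix on $H_d/f_tH_0$, we are left with $-tM_g$ modulo $t^2$.
\end{proof}

The second deformation starts from a divisor with a double component. For $h\in R_e$ and $f\in R_d$, let
$$\Theta\colon H_{d+2e}\to H_{d+e},\qquad \Theta(s)=\Tr(h^{p-2}f^{p-1}s).$$
Note that $\Theta(hs)=T_{hf}(s)$.

\begin{lemma}\label{lem_double}
Suppose that $h$ defines a smooth divisor $Z$, and that $P\subset X\smallsetminus Z$ is a finite set such that $H_{d+2e}(-P)\to H_{d+e}(Z)$ is surjective. Let $E$ be either $0$ or $H_0$, and let
$$\eta\colon H_{d+e}(Z)\to Q:=H_{d+e}/\bigl(T_{hf}(H_{d+e}(-P))+hfE\bigr)$$
be the map induced by the restriction of $\Theta$ to $H_{d+2e}(-P)$. Given $\phi\in R_{d+e}$, put $K=\ker T_{\phi|_Z}\subseteq H_{d+e}(Z)$ and $g_t=h(hf+t\phi)$. For general $t\in k$ we have
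$$\codim_{H_{d+2e}}\bigl(T_{g_t}(H_{d+2e}(-P))+g_tE\bigr)\leq\dim K+\dim Q-\dim\eta(K).$$
\end{lemma}

\begin{proof}
Let $I_t$ be the subspace on the left. For $t\neq0$, its image in $H_{d+e}(Z)$ is the image of $T_{\phi|_Z}$, which has codimension $\dim K$. Let $U=\{s\in H_{d+2e}(-P)\mid s|_Z\in K\}$. If $s\in U$, then $T_{g_t}(s)$ is divisible by $h$ for every $t$, and the quotient equals $\Theta(s)$ at $t=0$. Therefore $h^{-1}(I_t\cap hH_{d+e})$ contains the image of a family of maps on $U\oplus E$ whose image at $t=0$ is $\Theta(U)+hfE$. This last space has codimension $\dim Q-\dim\eta(K)$ in $H_{d+e}$, and we conclude by semicontinuity.
\end{proof}

\subsection{Restriction to hypersurfaces}
Fix $c\geq 1$ such that for every $m\geq c$, the bundle $A^m$ is very ample and $H^j(X,\Omega_X^i\otimes A^m)=0$ for all $i$ and all $j>0$. A divisor \emph{of degree $m$} is a member of $|A^m|$.

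\begin{lemma}\label{lem_Lefschetz}
Let $Y={\rm div}(f)$ be smooth, of degree at least $c$.
\begin{enumerate}
\item[i)] The map $H^j(X,\Omega^i_X)\to H^j(Y,\Omega^i_Y)$ is bijective for $i+j<n-1$, and injective for $i+j=n-1$.
\item[ii)] If $X$ satisfies $(*)$, then so does $Y$, and the residue identifies $K_f$ with the kernel of $\Tr$ on $H^0(Y,\omega_Y)$. In particular, $\dim K_f=b(Y)$.
\item[iii)] If $D\neq0$ is a sum of smooth divisors of degree at least $c$, with simple normal crossings, then $H^j(X,\Omega^i_X(\log D))=0$ for $i+j>n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By duality, $H^j(X,\Omega_X^i\otimes A^{-m})=0$ for $i+j<n$ and $m\geq c$. Consider the sequences
$$0\to\Omega_X^i(-Y)\to\Omega_X^i\to\Omega_X^i|_Y\to0,\qquad 0\to\Omega_Y^{i-1}(-Y)\to\Omega_X^i|_Y\to\Omega_Y^i\to0.$$
By induction on $i$, they show that $Y$ has the analogous vanishing property, and they then give i).

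Since $\Omega_X^i(\log Y)(-Y)$ is the kernel of $\Omega_X^i\to\Omega_Y^i$, assertion i) and duality give iii) for $D=Y$. We only used the above vanishing property, which passes to the strata of $D$. The general case of iii) thus follows by induction from
$$0\to\Omega_X^i(\log D')\to\Omega_X^i(\log(D'+Y))\to\Omega_Y^{i-1}(\log D'|_Y)\to0.$$

For ii), the condition on $H^i(Y,\cO_Y)$ follows from i). If $i<n-1$, then a section of $B^i_Y$ extends to a global form $\theta$ on $X$. By i), we have $d\theta=0$ and $C\theta=0$, where $C$ is the Cartier operator. Hence $\theta\in H^0(X,B_X^i)=0$. Finally, the cokernel of $H_d/fH_0\hookrightarrow H^0(Y,\omega_Y)$ is $H^1(X,\omega_X)$, on which $\Tr$ is bijective.
\end{proof}

The lemma gives the implication ii)$\Rightarrow$i) in Theorem~\ref{thm_main}. It also shows that the converse amounts to the assertion that $(*)$ implies $a(d)=0$ for $d\gg0$. This is clear for $n=1$.

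\begin{example}\label{ex_exact}
Without a hypothesis on $X$, it is not enough to discard the cohomology coming from $X$. Suppose that $0\neq\theta\in H^0(X,B_X^{n-1})$; for instance, $X$ can be a non-ordinary abelian surface. If $d\geq c$ is divisible by $p$, then $d\log f$ is globally defined for every smooth $Y={\rm div}(f)$ of degree $d$. The form $d\log f\wedge\theta$ has trace zero and nonzero residue, so $K_f\neq0$. Dually, Frobenius is not bijective on $H^{n-1}(Y,\cO_Y)/H^{n-1}(X,\cO_X)$.
\end{example}

\subsection{Divisors with simple normal crossings}
Let $D={\rm div}(f)=\sum_iD_i$ have simple normal crossings, and put $D_I=\bigcap_{i\in I}D_i$. The residue sequences give a filtration of $\omega_X(D)/\omega_X$ that is preserved by $\Tr$, with quotients $\omega_{D_I}$ for $I\neq\emptyset$. Therefore
\begin{equation}\label{eq_strata}
\dim K_f\leq\sum_{I\neq\emptyset}b(D_I).
\end{equation}
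This is the reduction to strata in \cite[Lemma~5.6 and Corollary~5.8]{MS}.

Every $d\geq c^2$ is the degree of a sum of general divisors of degrees $c$ and $c+1$. We call such a sum \emph{standard}. Its strata are general members of finitely many families, and $O(d^{n-1})$ of them have positive dimension. Thus (\ref{eq_strata}) gives, as in \cite{Koblitz},
\begin{equation}\label{eq_bound}
a(d)=O(d^{n-1}).
\end{equation}

\begin{lemma}\label{lem_Theta}
There is $e_0$ such that if $e\geq e_0$, and $d=0$ or $d\geq c^2$, then $\Theta$ is surjective for general $(h,f)\in R_e\times R_d$.
\end{lemma}

\begin{proof}
It is enough to treat the case when $Z={\rm div}(h)$ and $D={\rm div}(hf)$ are standard. The map is then $\Tr\colon H^0(X,\omega_X(D+Z))\to H^0(X,\omega_X(D))$. Let $\mathcal C^\bullet=\Omega_X^\bullet(\log D)(Z)$. Since $Z\leq (p-1)D$, the inclusion $\Omega_X^\bullet(\log D)\hookrightarrow\mathcal C^\bullet$ is a quasi-isomorphism by \cite[Lemma~3.3]{Hara}. By the Cartier isomorphism, the cycles and the boundaries of $F_*\mathcal C^\bullet$ fit in exact sequences
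$$0\to\mathcal Z^i\to F_*\mathcal C^i\to\mathcal B^{i+1}\to0,\qquad 0\to\mathcal B^i\to\mathcal Z^i\to\Omega_X^i(\log D)\to0.$$
We need to show that $H^1(X,\mathcal B^n)=0$.

The weight filtration of $\mathcal C^i$ has quotients that are sums of sheaves $\Omega_{D_I}^{i-|I|}\otimes A^e$. Serre vanishing on the finitely many types of general strata gives $e_0$, independent of $d$, such that $\mathcal C^i$ has no higher cohomology for $e\geq e_0$. Together with Lemma~\ref{lem_Lefschetz}~iii), the above sequences show that for $j\geq1$, the vanishing of $H^{j+1}(X,\mathcal B^{n-j})$ implies that of $H^j(X,\mathcal B^{n+1-j})$. Since $\mathcal B^0=0$, we are done.
\end{proof}

\section{Hypersurfaces with degenerate points}\label{sec_points}

In this section we show that suitable singular points concentrate the cokernel of $T_f$ at those points. We fix a variety $W$ of dimension $r$ satisfying $(*)$, and we \emph{assume that Theorem~\ref{thm_main} holds in dimensions at most $r$}. The spaces $R_d$ and $H_d$ refer to $W$, and $b=b(W)$. Note that for $d\gg0$ and general $f$, the map $T_f$ has corank $b$ on $H_d$.

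For $y\in W$, let $\oO_y=\cO_{W,y}/\frm_y^{[p]}$, where $\frm_y^{[p]}$ is generated by the $p$-th powers of the elements of $\frm_y$. A \emph{frame} at $y$ is an isomorphism $\oO_y\simeq k[x_1,\ldots,x_r]/(x_1^p,\ldots,x_r^p)$. Given a frame, let
$$\frq_y=(x_r^2,\ x_rx_{r-1}^2,\ \ldots,\ x_r\cdots x_2x_1^2)\subset\oO_y.$$
For $r=0$ this is the zero ideal. Order the monomials lexicographically, starting with the exponent of $x_r$. Then $\frq_y$ is spanned by the monomials larger than $\mu=x_1\cdots x_r$. Every monomial larger than $\mu^{p-1}$ has an exponent at least $p$, so
\begin{equation}\label{eq_lex}
\frq_y\cdot(\frq_y+(\mu))^{p-2}=0.
\end{equation}

An \emph{$N$-frame} $S$ consists of $N$ distinct ordered points, with a frame at each. We also write $S$ for the set of points. We say that $R_d$ \emph{separates} $S$ if it surjects onto $\bigoplus_{y\in S}\oO_y\otimes A^d$. A section $f\in R_d$ is \emph{degenerate at $S$} if it lies in $\frq_y$ for every $y\in S$. In this case (\ref{eq_local}) and (\ref{eq_lex}) give
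$$T_f(H_d)\subseteq H_d(-S).$$
Note that if $h$ defines a smooth divisor $Z$, and $f|_Z$ is degenerate at a frame on $Z$, then $hf$ is degenerate at the frame on $W$ obtained by adjoining $x_r=h$.

Let $\cP_N(d)$ be the set of pairs $(S,f)$, with $S$ an $N$-frame and $f\in R_d$ degenerate at $S$. If $r\geq1$ and $d\gg0$, then $R_d$ separates every $N$-frame. In this case $\cP_N(d)$ is a vector bundle over the variety of $N$-frames, hence it is irreducible.

\begin{lemma}\label{lem_variable}
Suppose that $r\geq1$, and fix $N\geq0$. For $d\gg0$ and general $(S,f)\in\cP_N(d)$, the map $T_f$ is bijective on $H_d(-S)/fH_0$. Furthermore, for $d'\gg d$ and general $(S,f,f')\in\cP_N(d)\times R_{d'}$, the map $T_{ff'}$ is bijective on $H_{d+d'}(-S)/ff'H_0$.
\end{lemma}

\begin{proof}
Both conditions are open, so it is enough to give examples. Let $m=r+1$ or $m=r+2$. By applying the theorem successively to the strata, we choose $N\ll d_1\ll\cdots\ll d_m$ such that general divisors $D_i={\rm div}(f_i)$ of degree $d_i$ have simple normal crossings, and $b(D_I)=0$ for all $I\neq\emptyset$.

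We now require $D_1,\ldots,D_r$ to contain $N$ given tangent directions, at distinct points forming a set $S$. As the directions and the $f_i$ vary, we get an irreducible family. Suppose that $I$ does not contain $\{1,\ldots,r\}$. Since fewer than $r$ ample divisors always meet in positive dimension, every tuple $(f_i)_{i\in I}$ occurs in the family. For a general member, all such $D_I$ are therefore smooth of the expected dimension, with $b(D_I)=0$ if $I\neq\emptyset$. Moreover, by Bertini's theorem, the divisor of $f_r\cdots f_m$ on the smooth curve $\Gamma=D_1\cap\cdots\cap D_{r-1}$ is $2S+G$, with $S+G$ reduced. Going up from $\Gamma$ to $W$, we see that $f_1\cdots f_r$ is degenerate at suitable frames on $S$.

Let $D=\sum_iD_i$, and let $\frm_S$ be the ideal of $S$. We use the exact sequence
$$0\to\omega_W(D-D_1)\to\frm_S\,\omega_W(D)\to\frm_S\,\omega_{D_1}(D-D_1)\to0,$$
and then the analogous ones on $D_1$, $D_1\cap D_2$, and so on, until we reach $\omega_\Gamma(S+G)$. We obtain a filtration of $\frm_S\omega_W(D)/\omega_W$, preserved by $\Tr$. Its quotients are sheaves $\omega_{D_I}$ as above, and the canonical sheaf of the reduced finite scheme $S+G$. Hence $\Tr$ is injective on the global sections of $\frm_S\omega_W(D)/\omega_W$. The two assertions follow by taking $f=f_1\cdots f_{r+1}$ and $f'=f_{r+2}$.
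\end{proof}

The next proposition also accounts for the forms coming from $W$. Its proof introduces the points one at a time on a fixed divisor, in the spirit of the m\'ethode d'Horace \cite{Hirschowitz}.

\begin{proposition}\label{prop_points}
With the above notation, the following hold.
\begin{enumerate}
\item[i)] Suppose that $r\geq1$, that $N\geq0$, and that $P\subset W$ has at most one point. For $d\gg0$ and general $(S,f)\in\cP_N(d)$, the codimension of $T_f(H_d(-P))$ in $H_d(-S)$ is at most $\max\{b+|P|-N,0\}$.
\item[ii)] For $d\gg0$, the space $H_d$ is spanned by the kernels of the $T_f$, where $(S,f)$ runs over the pairs in $\cP_{b+1}(d)$ with $T_f(H_d)=H_d(-S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on $r$. If $r=0$, then ii) follows by considering sections that vanish at exactly one point. Suppose now that $r\geq1$.

We prove i) by induction on $N$, the case $N=0$ being clear. Fix a general $Z={\rm div}(h)$ of large degree $e$, disjoint from $P$. It satisfies $(*)$ and $b(Z)=0$, and $\Tr(h^{p-2}H_{2e})=H_e$ by Lemma~\ref{lem_Theta}. Let $d\gg0$, and let $(S,f)\in\cP_N(d)$ be general. Then $S$ is disjoint from $Z\cup P$, the section $f$ does not vanish on $P$, and $f|_Z$ is general. In particular, $T_{f|_Z}$ is bijective on $H_d(Z)$.

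Let $\gamma$ be the codimension in i). We use the exact sequence
$$0\to H_d(-P)\overset{h}\to H_{d+e}(-P)\to H_d(Z)\to0,$$
and its analogues with $P$ replaced by $S$ and by $\emptyset$. They show that $T_{hf}(H_{d+e}(-P))$ has codimension $\gamma$ in $H_{d+e}(-S)$. Together with Lemma~\ref{lem_variable}, they also give
$$T_{hf}(H_{d+e})+hfH_0=H_{d+e}(-S).$$

The image of $\Theta$ lies in $H_{d+e}(-S)$. It contains $T_{hf}(H_{d+e})$, as well as $\Theta(fH_{2e})=fH_e$, so it equals $H_{d+e}(-S)$. We claim that the image of $H_{d+2e}(-P)$ is the same. Indeed, if $P=\{z\}$, then since $e$ is large, there is $\alpha\in H^0(W,\Omega_W^{r-1}(Z))$ with $d\alpha(z)\neq0$. The section $fh^2d\alpha$ is killed by $\Theta$, and does not vanish at $z$.

We apply Lemma~\ref{lem_double} with $E=0$. We have just seen that $\dim Q=N+\gamma$, and that $\eta$ has rank $\gamma$. By ii) for $Z$, there is $\overline\phi\in R_{d+e}(Z)$, degenerate at a frame at one point $y$, such that $K=\ker T_{\overline\phi}$ is a line, and $\eta(K)\neq0$ if $\gamma>0$. Lift it to $\phi\in R_{d+e}$ that is degenerate at $S$. Then $g_t=h(hf+t\phi)$ is degenerate at $S\cup\{y\}$. By the lemma, for general $t$ the codimension of $T_{g_t}(H_{d+2e}(-P))$ in $H_{d+2e}(-S-y)$ is at most $\max\{\gamma-1,0\}$. By semicontinuity, this gives i) for $N+1$.

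We now prove ii). Fix $z\in W$, and choose a very general $(S,f)\in\cP_{b+1}(d_z)$, with $d_z\gg0$. By i), both $H_{d_z}$ and $H_{d_z}(-z)$ are mapped onto $H_{d_z}(-S)$. Hence there is $s_z\in\ker T_f$ with $s_z(z)\neq0$. For $d\gg d_z$ and general $f'\in R_{d-d_z}$, the image of $T_{ff'}$ contains $f'H_{d_z}(-S)\supseteq ff'H_0$, so it equals $H_d(-S)$ by Lemma~\ref{lem_variable}. The kernel of $T_{ff'}$ contains $s_zf'$. The span in ii) thus contains $s_zR_{d-d_z}$. Finitely many of the $s_z$ have no common zero, and for $d\gg0$ the corresponding spaces $s_zR_{d-d_z}$ span $H_d$.
\end{proof}

\section{Pairs of tangent hypersurfaces}\label{sec_pairs}

In this section we study the smoothing of a union of two hypersurfaces. From now on, $X$ is a variety of dimension $n\geq2$ satisfying $(*)$, and we \emph{assume that Theorem~\ref{thm_main} holds in dimensions less than $n$}.

Given a frame $x_1,\ldots,x_n$ at $y\in X$, let $\frq'_y\subset\oO_y$ be generated by the monomials $x_{n-1}\cdots x_{i+1}x_i^2$, for $1\leq i\leq n-1$. Let $\cT_N(e,d)$ be the set of triples $(S,h,f)$, where $S$ is an $N$-frame separated by $R_e$ and by $R_d$, and where $h\in R_e$ and $f\in R_d$ satisfy
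$$h\in(x_n)\quad\text{and}\quad f\in(x_n)+\frq'_y\qquad\text{for all } y\in S.$$
This is a vector bundle over an open set of $N$-frames. We write $Z={\rm div}(h)$ and $Y={\rm div}(f)$. When these are smooth, they have the same tangent space at every $y\in S$, and $f|_Z$ is degenerate at $S$. We regard the elements of $K_h$ and $K_f$ as forms on $Z$ and $Y$, by Lemma~\ref{lem_Lefschetz}.

\begin{lemma}\label{lem_triples}
There is $e_1\geq c$ such that if $e\geq e_1$, $d\geq e+c$, and $N\leq a(e)+1$, then $\cT_N(e,d)$ is nonempty, and its general member has the following property:
\begin{enumerate}
\item[(A)] $Z$ and $Y$ are smooth, $\dim K_h=a(e)$, and $\dim K_f=a(d)$. The evaluation of $K_h$, and that of $K_f$, at any subset of $S$ has maximal rank.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $u_0,\ldots,u_n\in R_c$ such that the $u_i/u_0$ define an \'etale map from a dense open subset of $X$ to $\mathbf A^n$. Let $q=\lceil N^{1/n}\rceil$. The image of this map contains a product of $n$ sets with $q$ elements each. Polynomials of degree less than $pq$ in each variable surject onto the sum of the $\oO_y$ over this product. By lifting its points to $X$, we get an $N$-frame separated by $R_m$ for every $m\geq cnpq+c$. Since $q=O(e^{1-1/n})$ by (\ref{eq_bound}), this proves nonemptiness for large $e$.

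The variety of tuples $(h,y_1,\ldots,y_N)$, with $y_i$ a smooth point of ${\rm div}(h)$, is smooth over $R_e$. An open subset of it is dominated by $\cT_N(e,d)$, as we see by choosing frames with $x_n=h$. For a general triple, $S$ therefore consists of $N$ general points on a general hypersurface $Z$. The same argument applies to $Y$, and this gives (A).
\end{proof}

Fix $e\geq e_1$ and a very general $h\in R_e$. Let $\cT_N(h,d)$ be the fiber of $\cT_N(e,d)$ over $h$. For $d\gg0$, it is irreducible, it dominates the variety $\cP_N(d)$ attached to $Z$, and its general member satisfies (A). Since $Z$ satisfies $(*)$ and $b(Z)=a(e)$, we may apply the results of \S\ref{sec_points} to $Z$.

Consider a general member of $\cT_N(h,d)$. We trivialize $A$ at the points of $S$, and we may assume that $x_n=h$ in each frame. For $y\in S$, choose $w_y\in H_{d+e}$ with value $1$ at $y$ and value $0$ at the other points of $S$. Let $Q_S$ be the cokernel of $T_{hf}$ on the middle term of
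$$0\to H_d/fH_0\overset{h}\to H_{d+e}(-S)/hfH_0\to H_d(Z)(-S)\to0.$$
Let $\delta_y\in Q_S$ be the class of $T_{hf}(w_y)$, and let $\pi\colon Q_S\to Q_Z$ be the projection onto the cokernel of $T_{f|_Z}$ on the last term.

By Lemma~\ref{lem_variable}, the kernel and the cokernel on the last term have dimension $a(e)$. The kernel on the middle term contains $hK_f\oplus fK_h$, and therefore equals this space. Consequently,
\begin{equation}\label{eq_corank}
\dim K_{hf}=a(d)+a(e)+N-\dim\langle\delta_y\mid y\in S\rangle.
\end{equation}
By Proposition~\ref{prop_points}~i), the $\pi(\delta_y)$ span a subspace of dimension $\min\{N,a(e)\}$. Since $\cP_N(d)$ is irreducible and invariant under permutations of the points, we conclude that
\begin{enumerate}
\item[(B)] any $\min\{N,a(e)\}$ of the vectors $\pi(\delta_y)\in Q_Z$ are linearly independent.
\end{enumerate}

We identify $\omega_Y(y)=\omega_Z(y)$ with $k$, and define
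$$\ev=(\ev_y)_{y\in S}\colon K_f\oplus K_h\to k^N,\qquad\ev_y(\alpha,\beta)=\alpha(y)-\beta(y).$$
The following computation produces the terms of rank one. In each $\oO_y$ we put $\mu=x_1\cdots x_{n-1}$.

\begin{proposition}\label{prop_limit}
With the above notation, let $\psi\in R_d$ have image $\mu$ in every $\oO_y$, and let $f_t=f+t^p\psi$. The spaces $K_{hf_t}$ and $Q_{hf_t}$, for general $t$, extend to vector bundles near $t=0$, with fibers $K_f\oplus K_h$ and $Q_S$ at $0$. If $g\in R_{d+e}$ has image $\lambda_y\mu$ in $\oO_y$, with $\lambda_y\in k$, then $tM_g\colon K_{hf_t}\to Q_{hf_t}$ extends to $t=0$, where it becomes
\begin{equation}\label{eq_limit}
u\mapsto\sum_{y\in S}\bigl(\kappa_y\lambda_y\ev_y(u)\bigr)^{1/p}\delta_y.
\end{equation}
Here the $\kappa_y$ are nonzero constants, independent of $g$.
\end{proposition}

\begin{proof}
In $\oO_y$ we write $f=\gamma x_n+\phi$, where $\phi\in\frq'_y$ does not involve $x_n$. Since $Y$ is smooth, $\gamma$ is a unit. Put $\epsilon=t^p$ and $\phi_t=\phi+\epsilon\mu$, and let $\Pi=(x_1\cdots x_n)^{p-1}$. By (\ref{eq_lex}), we have
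$$\phi_t^{p-1}=\epsilon^{p-1}\mu^{p-1},\qquad\mu\phi_t^{p-2}=\epsilon^{p-2}\mu^{p-1},\qquad\mu\phi_t^{p-1}=0.$$
In particular, $(hf_t)^{p-1}=\epsilon^{p-1}\Pi$, so that
\begin{equation}\label{eq_value}
T_{hf_t}(s)(y)=t^{p-1}s(y)^{1/p}.
\end{equation}
Thus $T_{hf_t}$ preserves $H_{d+e}(-S)$, and for $t\neq0$ it is bijective on the quotient $k^N$. We may then compute $K_{hf_t}$ and $Q_{hf_t}$ on $H_{d+e}(-S)/hf_tH_0$. On this space the kernel contains $hK_{f_t}\oplus f_tK_h$. Equality holds at $t=0$, hence near $0$. This gives the first assertion.

Let $u_t=h\alpha_t+f_t\beta$ be a local section of the kernel bundle, where $\alpha_t\in H_d$ and $\beta\in H_e$. In $\oO_y$ we have
\begin{align*}
(hf_t)^{p-2}\mu u_t&=x_n^{p-1}\mu\phi_t^{p-2}\alpha_t+x_n^{p-2}\mu\bigl(\phi_t^{p-1}-\gamma x_n\phi_t^{p-2}\bigr)\beta\\
&=\epsilon^{p-2}\ell_y(t)\,\Pi,\qquad\text{where }\ell_y(t)=\alpha_t(y)-\gamma(y)\beta(y).
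\end{align*}
By taking the residues of $\alpha_0/f$ and $\beta/h$, we see that $\ell_y(0)=\gamma(y)\ev_y(u_0)$. Together with (\ref{eq_value}), the above formula shows that
$$t\Tr\bigl((hf_t)^{p-2}gu_t\bigr)-T_{hf_t}\Bigl(\sum_{y\in S}\lambda_y\ell_y(t)w_y\Bigr)$$
lies in $H_{d+e}(-S)$. It represents $tM_g(u_t)$ for $t\neq0$. At $t=0$ its class is (\ref{eq_limit}), with $\kappa_y=-\gamma(y)$.
\end{proof}

\begin{corollary}\label{cor_rank}
If $\ev$ is surjective and the $\delta_y$ are linearly independent, then $a(d+e)\leq a(d)+a(e)-N$.
\end{corollary}

\begin{proof}
Take $\lambda_y=1$ for all $y$. The map (\ref{eq_limit}) has rank $N$, so $M_g$ has rank at least $N$ on $K_{hf_t}$ for general $t$. Now apply Lemma~\ref{lem_first}.
\end{proof}

\begin{corollary}\label{cor_constant}
There is $a\geq0$ such that $a(d)=a$ for all $d\gg0$.
\end{corollary}

\begin{proof}
If $N=a(e)$, then the hypotheses of Corollary~\ref{cor_rank} hold by (A) and (B). For every $e\geq e_1$ we therefore have $a(d+e)\leq a(d)$ when $d\gg0$. In particular, $a=\liminf_d a(d)$ is finite. Choose a large $d_0$ with $a(d_0)=a$. By using $e=e_1$ and $e=e_1+1$ repeatedly, we get $a(d)\leq a$ for all $d\gg d_0$.
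\end{proof}

\section{The invertibility of the Hasse--Witt matrix}\label{sec_proof}

It remains to show that the constant in Corollary~\ref{cor_constant} vanishes. The idea is to use one more point of tangency than in its proof.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We argue by induction on $n$. By the discussion following Lemma~\ref{lem_Lefschetz}, we may assume that we are in the setting of \S\ref{sec_pairs}, and we need to show that $a=0$. Suppose that $a>0$, and let $N=a+1$.

Fix a large $e$ with $a(e)=a$, and a very general $h\in R_e$. For all $d\gg0$, we have the following two properties. First, $\Theta$ is surjective for general $f\in R_d$, by Lemma~\ref{lem_Theta}. Second, $\ev$ is surjective for a general member of $\cT_N(h,d)$, by Lemma~\ref{lem_forms} below. Since $a(d+e)=a$, Corollary~\ref{cor_rank} shows that the $\delta_y$ are linearly dependent. By (\ref{eq_corank}) and semicontinuity, we obtain
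\begin{equation}\label{eq_lower}
\dim K_{hf}\geq2a+1\quad\text{for all } (S,h,f)\in\cT_N(h,d)\text{ with } f\neq0,\text{ and all } d\gg0.
\end{equation}
We will construct a triple in $\cT_N(h,d+e)$ that violates this inequality.

For general $f\in R_d$, the space $K_{hf}$ contains $hK_f\oplus fK_h$. By Proposition~\ref{prop_limit} and semicontinuity, its dimension is exactly $2a$. Lemma~\ref{lem_first} then shows that every $M_g\colon K_{hf}\to Q_{hf}$ has rank at most $a$.

\medskip
\noindent{\bf Claim}. For general $f\in R_d$, there is a subspace $Q'\subset Q_{hf}$ of dimension $a$ that contains the image of $M_g$ for every $g\in R_{d+e}$. Furthermore, $M_\phi(fK_h)=Q'$ for general $(S',h,\phi)\in\cT_N(h,d+e)$.
\medskip

To prove this, we start from a general member of $\cT_N(h,d)$, with frame $S$. Choose a plane in $k^N$ whose nonzero vectors $(\lambda_y)$ have at most one zero coordinate. Lift it to a plane $G\subset R_{d+e}$, as in Proposition~\ref{prop_limit}. By (B) and the surjectivity of $\ev$, the composition of (\ref{eq_limit}) with $\pi$ is surjective for every nonzero $g\in G$.

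Since $\mathbf P(G)$ is complete, this property persists under deformation: first to $f_t$, then to a general $f$, and then to a general plane. Thus, for general $f$, there is a quotient $\pi\colon Q_{hf}\to k^a$ such that $\pi M_g$ is surjective for all nonzero $g$ in a general plane $G$. As $\rank M_g\leq a$, the image of such an $M_g$ is a complement to $\ker\pi$. These complements form an affine space, so the image is constant on $\mathbf P(G)$. Two general elements of $R_{d+e}$ span a general plane. Hence all general $M_g$ have the same image $Q'$, and $Q'$ contains the image of every $M_g$.

For the second assertion, note that the injectivity of $M_\phi$ on $fK_h$ is an open condition on an irreducible variety of tuples $(f,S',\phi)$. It is therefore enough to give one example. Choose $S'$ disjoint from $S$. Take $\phi$ to be zero in $\oO_y$ at the points of $S'$ and at one point of $S$, and equal to $\mu$ at the other $a$ points of $S$. By (A) and (B), the map (\ref{eq_limit}) for $g=\phi$ is injective on $K_h$. Hence $M_\phi$ is injective on $f_tK_h$ for general $t$. This proves the Claim.

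Fix a general $f\in R_d$, and apply Lemma~\ref{lem_double} with $P=\emptyset$ and $E=H_0$. The map $\eta\colon H_{d+e}(Z)\to Q_{hf}$ is surjective. Since $\dim Q'=a<2a$, the subspace $\eta^{-1}(Q')$ is proper. Let $(S',h,\phi)\in\cT_N(h,d+e)$ be general, and put $K=\ker T_{\phi|_Z}$. By Proposition~\ref{prop_points} for $Z$, we have $\dim K=a+1$ and $\eta(K)\not\subseteq Q'$.

On the other hand, if $\beta\in H_e$ represents an element of $K_h$, then $(\phi\beta)|_Z\in K$, and
$$\eta\bigl((\phi\beta)|_Z\bigr)=[\Tr(h^{p-2}f^{p-1}\phi\beta)]=M_\phi(f\beta).$$
By the Claim, $\eta(K)$ contains $Q'$. Therefore $\dim\eta(K)=a+1$, and Lemma~\ref{lem_double} gives, for general $t$,
$$\dim K_{h(hf+t\phi)}\leq(a+1)+2a-(a+1)=2a.$$
Since $(S',h,hf+t\phi)\in\cT_N(h,d+e)$, this contradicts (\ref{eq_lower}).
\end{proof}

The remaining lemma is where we exclude the forms in Example~\ref{ex_exact}.

\begin{lemma}\label{lem_forms}
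Suppose that $a>0$. Let $e\geq e_1$ and $d\geq e+c$ be such that $a(e)=a(d)=a$, and such that $R_e$ separates every $(a+3)$-frame. Then $\ev$ is surjective for a general member of $\cT_{a+1}(e,d)$.
\end{lemma}

\begin{proof}
Suppose that this is not the case. By (A), for a general triple, $K_h$ and $K_f$ have as image the same hyperplane in $\bigoplus_{y\in S}\omega_Z(y)$. Once $S$ is fixed, $h$ and $f$ vary independently. Hence, for general $h$ and general points $y_1,\ldots,y_{a+1}\in Z$, the image of $K_h$ in $\bigoplus_i\omega_Z(y_i)$ depends only on the points and on the ideals $(h)\subset\oO_{y_i}$. We will deduce that the forms in $K_h$ come from $X$.

Fix general points $y_1,\ldots,y_a$, and general classes $j_i\in\frm_{y_i}\oO_{y_i}\otimes A^e$. Let $\Lambda\subset R_e$ be the affine space of sections with these classes. Let $\Lambda^\circ\subseteq\Lambda$ be the dense open subset on which $Z$ is smooth and $K_h\to\bigoplus_{i\leq a}\omega_Z(y_i)$ is bijective. The target does not depend on $h$. Fix a nonzero vector in it, and let $\theta_h\in K_h$ be the corresponding form.

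Put $X^\circ=X\smallsetminus\{y_1,\ldots,y_a\}$, and let $J\to X^\circ$ be the vector bundle with fibers $\frm_y\oO_y\otimes A^e$. The incidence variety
$$\mathcal I=\{(h,y)\in\Lambda\times X^\circ\mid h(y)=0\}$$
is an affine space bundle over $J$. The formula $\sigma(h,y)=dh\wedge\theta_h(y)$ defines a section of the pull-back of $\omega_X\otimes A^e$ to $\mathcal I$, regular over $\Lambda^\circ$. By the first paragraph, $\sigma$ is constant on the general fibers of $\mathcal I\to J$. It thus comes from a rational section $\sigma(y,j)$ on $J$, and this satisfies
\begin{equation}\label{eq_unit}
\sigma(y,uj)=u(y)\sigma(y,j)\quad\text{for all units } u\in\oO_y.
\end{equation}

We claim that $\sigma$ is regular on $J$. Otherwise it has a pole along a prime divisor $\Delta\subset J$. The inverse image $\widetilde\Delta\subset\mathcal I$ is irreducible, of dimension $\dim\Lambda+n-2$, and its image in $\Lambda$ misses $\Lambda^\circ$. Every nonempty fiber of $\widetilde\Delta\to\Lambda$ therefore has dimension $n-1$. The classes lying in $\frm_y^2$ have codimension $n\geq2$ in $J$. Hence we can find $(y,j)\in\Delta$ and $(y',j')\notin\Delta$, with $y\neq y'$, such that $j$ and $j'$ have nonzero linear parts. By our assumption on $R_e$ and Bertini's theorem, there is $h\in\Lambda$ with these two classes such that $Z$ is smooth, hence irreducible. The fiber of $\widetilde\Delta$ over $h$ is a closed subset of $Z\cap X^\circ$ that contains $y$ but not $y'$. Its dimension is thus less than $n-1$, a contradiction.

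It follows that $\sigma(y,j)$ is a polynomial in $j$. By (\ref{eq_unit}) for constant $u$, it is linear. By (\ref{eq_unit}) for $u\in1+\frm_y$, it vanishes on $\frm_y^2$. Therefore $\sigma(y,j)=dj\wedge\theta(y)$, for a form
$$\theta\in H^0(X^\circ,\Omega_X^{n-1})=H^0(X,\Omega_X^{n-1}).$$
For every $h\in\Lambda^\circ$ we have $\theta|_Z=\theta_h$, a nonzero form of trace zero.

We next show that $\theta$ is closed. Trivialize $A$ near $y$. Since the trace commutes with residues, we have $\Tr(j^{p-1}dj\wedge\theta)(y)=0$ for general $(y,j)\in J$, and hence for all $(y,j)\in J$. Take $j=x_n+\epsilon(x_1\cdots x_{n-1})^{p-1}$. The coefficient of $\epsilon$ in $j^{p-1}dj$ is $d\Pi$, where $\Pi=(x_1\cdots x_n)^{p-1}$. We get
$$0=\Tr(d\Pi\wedge\theta)(y)=-\Tr(\Pi\,d\theta)(y),$$
so $d\theta(y)=0$ by (\ref{eq_local}).

Finally, $(C\theta)|_Z=\Tr(\theta_h)=0$, hence $C\theta=0$ by Lemma~\ref{lem_Lefschetz}~i). Thus $\theta$ is a nonzero section of $B_X^{n-1}$, contradicting $(*)$.
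\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor_ci} and \ref{cor_curves}]
The sequence $0\to\cO_X\to F_*\cO_X\to B^1_X\to0$ shows that Frobenius is bijective on all $H^i(X,\cO_X)$ if and only if $B_X^1$ has no cohomology. In particular, an ordinary variety satisfies $(*)$. The first assertion in Corollary~\ref{cor_ci} follows by applying Theorem~\ref{thm_main} repeatedly. On a curve $Y$, the only sheaf to consider is $B^1_Y$. On a surface $Y$ we also have $B^2_Y$, which is Serre dual to $B_Y^1$. This completes the proof of Corollary~\ref{cor_ci}.

For Corollary~\ref{cor_curves}, let $W\subseteq X$ be a smooth complete intersection surface of large degrees, and let $\Gamma\subset W$ be a general curve of large degree. By Lemma~\ref{lem_Lefschetz}, we have
$$H^1(X,\cO_X)=H^1(W,\cO_W)\hookrightarrow H^1(\Gamma,\cO_\Gamma).$$
Since $H^0(W,B^1_W)$ is the kernel of Frobenius on $H^1(W,\cO_W)$, the surface $W$ satisfies $(*)$ precisely when Frobenius is bijective on $H^1(X,\cO_X)$. The first assertion now follows from the theorem.

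Finally, let $X$ be an ordinary abelian variety. The case of elliptic curves is trivial, so suppose that $\dim X\geq2$. The curve $\Gamma$ is ordinary. By the above injection, it is not contained in a translate of a proper abelian subvariety. Hence its Jacobian surjects onto $X$.
\end{proof}

\begin{thebibliography}{HLYY}

\bibitem[AS]{AS}
A.~Adolphson and S.~Sperber, $A$-hypergeometric series and the Hasse--Witt matrix of a hypersurface, arXiv:1601.05127.

\bibitem[BK]{BK}
S.~Bloch and K.~Kato, $p$-adic \'etale cohomology, Publ. Math. IH\'ES \textbf{63} (1986), 107--152.

\bibitem[Ha]{Hara}
N.~Hara, A characterization of rational singularities in terms of injectivity of Frobenius maps, Amer. J. Math. \textbf{120} (1998), 981--996.

\bibitem[Hi]{Hirschowitz}
A.~Hirschowitz, La m\'ethode d'Horace pour l'interpolation \`a plusieurs variables, Manuscripta Math. \textbf{50} (1985), 337--388.

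\bibitem[HLYY]{HLYY}
A.~Huang, B.~Lian, S.-T.~Yau, and C.~Yu, Hasse--Witt matrices, unit roots and period integrals, arXiv:1801.01189.

\bibitem[Il]{Illusie}
L.~Illusie, Ordinarit\'e des intersections compl\`etes g\'en\'erales, in \emph{The Grothendieck Festschrift}, Vol.~II, Progr. Math. \textbf{87}, Birkh\"auser, 1990.

\bibitem[Ka]{Katz}
N.~Katz, Le niveau de la cohomologie des intersections compl\`etes, Expos\'e XXI in SGA~7~II, Lecture Notes in Math. \textbf{340}, Springer, 1973.

\bibitem[Ko]{Koblitz}
N.~Koblitz, $p$-adic variation of the zeta-function over families of varieties defined over finite fields, Compositio Math. \textbf{31} (1975), 119--218.

\bibitem[Mi]{Miller}
L.~Miller, \"Uber gew\"ohnliche Hyperfl\"achen I, J. Reine Angew. Math. \textbf{282} (1976), 96--113.

\bibitem[MS]{MS}
M.~Musta\c{t}\u{a} and V.~Srinivas, Ordinary varieties and the comparison between multiplier ideals and test ideals, Nagoya Math. J. \textbf{204} (2011), 125--157.

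\end{thebibliography}

\end{document}
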